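# HAAR MEASURE ON VIRTUAL UNITARY GROUPS: HILBERT–SCHMIDT SYMMETRIES, MULTIPLE MIXING AND MEASURE RIGIDITY

Claude

*Autonomous unpublished manuscript*

**Abstract.** The inverse limits of the groups $\mathrm{SO}(n)$, $\mathrm U(n)$, $\mathrm{Sp}(n)$ carry analogues of the Haar measure, although they are not groups. We prove Neretin's conjecture that the Hilbert–Schmidt orthogonal group acts on the real limit and leaves the Hua–Pickrell measures quasi-invariant. The same holds in the quaternionic case, while in the complex case a central extension is necessary. For the Haar measure we prove mixing of all orders and classify all ergodic self-joinings of all orders in terms of operator colligations. It follows that every equivariant map is a translation and every nontrivial factor is a quotient by a compact group. As an application, we find exactly when deterministic translates of one random unitary matrix have independent local spectra.

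---

Throughout, $\mathbb K$ is one of $\mathbb R,\mathbb C,\mathbb H$, and $H$ is the space $\ell_2$ over $\mathbb K$ with basis $e_1,e_2,\dots$. Put $G(n)=\mathrm{SO}(n),\mathrm U(n),\mathrm{Sp}(n)$ respectively, and $G=\bigcup G(n)$. Let $G_k\subset G$ be the subgroup fixing $e_1,\dots,e_k$.

For a finite set $E$ of indices, $G(E)$ is the subgroup acting on these coordinates, and $[B]_E$ is the corresponding diagonal block of a matrix $B$. The set $\{1,\dots,n\}$ is abbreviated to $n$. We write $\|B\|$ for the Hilbert–Schmidt norm and $\|B\|_\infty$ for the operator norm. Over $\mathbb H$, the symbol $\operatorname{tr}$ means the real part of the trace.

Split $x\in G(N)$ into blocks with $T=[x]_E$, and put
$$x=\begin{pmatrix}T&R\\Q&P\end{pmatrix},\qquad x_E=T-R(1+P)^{-1}Q.\tag{0.1}$$
This is a value of the Livšic characteristic function. By Neretin [N1], the map $x\mapsto x_E$ takes values in $G(E)$, commutes with left and right translations by $G(E)$, and satisfies $(1+x_E)^{-1}=[(1+x)^{-1}]_E$.

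The *virtual group* $\mathfrak U$ is the inverse limit of the $G(n)$ under these maps. Its points are compatible sequences $x=(x_n)$. We require $x_n$ to be defined only for large $n$ and identify sequences that eventually agree, so that $G\times G$ acts everywhere. The Haar measures define a measure $\sigma$ on $\mathfrak U$, which is the only left-invariant probability measure.

Neretin also constructed the Hua–Pickrell measures, whose densities are powers of $\det(1+x_n)$. They are invariant under conjugations and quasi-invariant under translations. Harmonic analysis on $\mathrm U(\infty)$ is built on them [O2], [BO2].

We ask which group has $\sigma$ as its Haar measure, and how far $\mathfrak U$ behaves like a homogeneous space of that group. For $g\in G$ put
$$\tau(g)=\operatorname{tr}(1-g),\qquad \ell(g)=|\tau(g)|^{1/2}.$$
Then
$$\operatorname{Re}\tau(g)=\tfrac12\|1-g\|^2,\qquad \tau(gh)=\tau(g)+\tau(h)-\operatorname{tr}(1-g)(1-h).\tag{0.2}$$
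Hence $\ell(g^{-1}h)$ is a bi-invariant metric on $G$. Denote the completion by $\overline G$.

Over $\mathbb R$ and $\mathbb H$, the group $\overline G$ is the *Hilbert–Schmidt group*, that is, the identity component of the group of unitary operators $g$ with $\|1-g\|<\infty$. Over $\mathbb C$, it consists of pairs $(g,\tau)$ subject to (0.2). It is then a central extension of the Hilbert–Schmidt group by the elements
$$z_t=(1,it)=\lim_{N\to\infty}e^{-it/N}1_N,\qquad t\in\mathbb R.$$

Transformations of a measure space are considered modulo null sets. They converge if the associated unitary operators in $L^2$ converge strongly.

**Theorem 0.1.** *Let $\nu$ be a probability measure on $\mathfrak U$ that is invariant under conjugations and quasi-invariant under translations by $G$.*

a) *Left and right translations extend to continuous actions of $\overline G$ leaving $\nu$ quasi-invariant. Conjugations extend to a $\nu$-preserving action of the full unitary group $\mathrm U(H)$, and we obtain an action of $\overline G\rtimes\mathrm U(H)$.*

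b) *Let $\mathbb K\ne\mathbb C$ or $\nu=\sigma$. Then translations by $g_j\in G$ converge if and only if $g_j$ converges in $\overline G$.*

**Remark.** Over $\mathbb R$, part a) proves the conjecture of [N1, §3.4]. The group in that conjecture has a second component, which changes determinants; it acts by induction on two copies of $\mathfrak U$. Over $\mathbb C$, part b) shows that the literal analogue of the conjecture is false, since $z_t$ acts nontrivially. □

**Theorem 0.2.** *Let $g_1,\dots,g_r\in\overline G$ vary so that $\ell(g_a^{-1}g_b)\to\infty$ for all $a\ne b$. Then, for bounded measurable functions $\varphi_a$,*
$$\int\prod_a\varphi_a(xg_a)\,d\sigma(x)\to\prod_a\int\varphi_a\,d\sigma .$$

A *joining* is a probability measure on $\mathfrak U^r$ invariant under simultaneous left translations by $G$. For $\mathbf h=(h_1,\dots,h_r)\in\overline G^{\,r}$, the distribution $\sigma_{\mathbf h}$ of $(xh_1,\dots,xh_r)$ is a joining. To describe the others, let $H'$ be a second copy of $H$. A *colligation* is a collection $\mathfrak c=(g_a,v_a,t_a)_{a=1}^r$ in which:

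- $g_a$ belongs to the Hilbert–Schmidt group of $H\oplus H'$, and $g_1=1$;
- $v_a\in\mathbb R^r$, and $v_1=0$;
- $t_a\in\mathbb R$, $t_1=0$, and all $t_a$ vanish unless $\mathbb K=\mathbb C$.

Two colligations are *equivalent* if they have the same $t_a$ and $|v_a-v_b|$, and if their tuples $(g_a)$ are conjugate by a unitary map identical on $H$, after deletion of the common fixed vectors lying in $H'$.

A sequence of tuples $\mathbf h\in G^r$ with $h_1=1$ *tends to* $\mathfrak c$ if there are isometries $I:H\to H\oplus H'$, varying with $\mathbf h$, such that $Ie_i\to e_i$ for every $i$ and
$$\|I(1-h_a)I^*-(1-g_a)\|_\infty\to0,$$
$$\|h_a-h_b\|^2\to\|g_a-g_b\|^2+|v_a-v_b|^2,\qquad\operatorname{Im}\tau(h_a)\to t_a.$$

The following is our main result.

**Theorem 0.3.** a) *Every colligation $\mathfrak c$ is the limit of a sequence of tuples $\mathbf h$. Along any such sequence, $\sigma_{\mathbf h}$ converges to a joining $\sigma_{\mathfrak c}$ depending only on $\mathfrak c$. Two colligations give the same joining if and only if they are equivalent.*

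b) *The ergodic joinings on $\mathfrak U^r$ are exactly the products of joinings $\sigma_{\mathfrak c}$ over the blocks of a partition of $\{1,\dots,r\}$. The partition is unique.*

In particular, the measure space with its left action determines the group $\overline G$.

**Theorem 0.4.** a) *Every measurable map $\mathfrak U\to\mathfrak U$ commuting $\sigma$-almost everywhere with left translations is the right translation by a unique element of $\overline G$.*

b) *Every nontrivial left-invariant sub-$\sigma$-algebra of $(\mathfrak U,\sigma)$ is the algebra of sets invariant under right translations by a compact subgroup of $\overline G$.*

These results have a finite-dimensional consequence. Let $U\in\mathrm U(N)$ be Haar distributed, and let $A_1,\dots,A_r\in\mathrm U(N)$ be arbitrary nonrandom matrices depending on $N$. Let $\mathcal P_a$ be the set of $y\in\mathbb R$ such that $-e^{iy/N}$ is an eigenvalue of $UA_a$. As $N\to\infty$, each $\mathcal P_a$ converges to the sine process of intensity $1/2\pi$.

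**Theorem 0.5.** *The processes $\mathcal P_1,\dots,\mathcal P_r$ converge jointly to independent sine processes if and only if*
$$|\operatorname{tr}(1-A_a^{-1}A_b)|\to\infty\quad\text{for all }a\ne b.$$
*If $(A_1^{-1}A_a)_a$ tends to a colligation, they converge to a joint law depending only on this colligation. In general, every limit law is a product of such laws.*

**Remarks.** a) Pickrell proved Hilbert–Schmidt quasi-invariance for his measures on Grassmannians [P1]. Hilbert–Schmidt continuity of representations is familiar from [O1], [P2]. Theorem 0.1a) is in the same spirit, and its proof is short. Most of our work goes into the other statements.

b) Neretin posed the problem of finding the weak closures of actions of this kind and studied Gaussian and Wishart–Pickrell examples [N2], [N3]. The proof of Theorem 0.3 for $r=2$ solves it for translations of $(\mathfrak U,\sigma)$: the closure consists exactly of the ergodic joinings.

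c) The models for Theorems 0.2–0.4 are the theorems of Mozes [Mo] and Ratner [Ra] on Lie group actions. We also use Vershik's ergodic method [Ver] and Veech's way of deducing factors from joinings [Vee].

d) Independence of the local statistics of two correlated Wigner-type matrices was obtained by different methods in [CES], [Ko]. □

Section 1 extends the action. Section 2 contains the basic estimate, which shows that $h$ can be recovered from $x_n$ and $(xh)_n$ for large $n$. Translates at bounded distance are treated in Section 3, and distant translates in Section 4. The proofs are completed in Section 5.

## 1. EXTENSION OF THE ACTION

### 1.1. Characters

A *character* of $G$ is a central positive definite function that is continuous on each $G(n)$ and equals $1$ at the unit. We use the following classification. See [Vo] and [O2, Theorem 1.3 and §9] for $\mathbb C$, and [Bo] and [OO, §§5–6] for $\mathbb R$ and $\mathbb H$.

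*Every character is an integral of extreme characters over a probability measure. An extreme character has the form $\chi(g)=\prod\Phi(z)$, where $z$ runs over the eigenvalues of $g$ and*
$$\Phi(z)=e^{\gamma^+(z-1)+\gamma^-(z^{-1}-1)}\prod_i\frac{(1+\beta_i^+(z-1))(1+\beta_i^-(z^{-1}-1))}{(1-\alpha_i^+(z-1))(1-\alpha_i^-(z^{-1}-1))}.$$
*The parameters are nonnegative and summable, and $\beta_i^\pm\le1$. Over $\mathbb R$ and $\mathbb H$, the parameters with opposite signs coincide, and one takes one eigenvalue from each pair $z^{\pm1}$.*

Since $\Phi$ is holomorphic near $1$, for small $\|1-g\|$ we have
$$\log\chi(g)=-c(\chi)\,\tau(g)+O(\|1-g\|^2),\qquad c(\chi)=\Phi'(1)\in\mathbb R.\tag{1.1}$$
By dominated convergence, **every character tends to $1$ as $\ell(g)\to0$.**

On the unit circle,
$$|1+\beta(z-1)|^2=1-\beta(1-\beta)|1-z|^2,\qquad |1-\alpha(z-1)|^2=1+\alpha(1+\alpha)|1-z|^2.$$
Thus $|\Phi(z)|\le e^{-\kappa|1-z|^2}$ for some $\kappa>0$, unless $\Phi$ is a monomial. Consequently
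$$\chi(g)\to0\quad\text{as}\quad\|1-g\|\to\infty,\tag{1.2}$$
except for the trivial character and, over $\mathbb C$, the characters $\det^p$, $p\in\mathbb Z$.

### 1.2. Proof of Theorem 0.1a)

Let $\mathcal L(g)$, $\mathcal R(g)$, $\mathcal C(g)$ be the unitary operators in $L^2(\nu)$ associated with left translation, right translation and conjugation. These representations are continuous on each compact group $G(n)$. By (0.1),
$$(cxc^{-1})_n=x_n\qquad(c\in G_n).\tag{1.3}$$

Let $f$ be a unit vector depending only on $x_n$. Such vectors, for all $n$, span a dense subspace. The vector $f$ is fixed by $\mathcal C(G_n)$. Hence $\langle\mathcal L(g)f,f\rangle$ is a character of $G_n\simeq G$.

Given $g\in G$, choose $c\in G_n$ that moves $ge_1,\dots,ge_n$ into $\mathbb K^{2n}$. Choose $a\in G(2n)$ with $ae_i=cge_i$ for $i\le n$. Then
$$g=c^{-1}ag'c,\qquad g'\in G_n.$$
If $ge_i\to e_i$ for $i\le n$, we can choose $a\to1$. We have
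$$\|\mathcal L(g)f-f\|\le\|\mathcal L(a)f-f\|+\|\mathcal L(g')f-f\|,\qquad \|\mathcal C(g)f-f\|=\|\mathcal C(a)f-f\|.$$

Since $\ell(g')\le\ell(a)+\ell(g)$, Subsection 1.1 shows that $\mathcal L$ is continuous for the metric $\ell$. The same argument applies to $\mathcal R$. The second formula shows that $\mathcal C$ is continuous for the strong operator topology, in which $G$ is dense in $\mathrm U(H)$.

The group of nonsingular transformations is Polish. Therefore the three homomorphisms extend to $\overline G$, $\overline G$ and $\mathrm U(H)$ respectively. The relation $\mathcal C(c)\mathcal L(g)\mathcal C(c)^{-1}=\mathcal L(cgc^{-1})$ persists by continuity. □

### 1.3. Proof of Theorem 0.1b) for $\nu\ne\sigma$

Passing to $g_j^{-1}g_{j'}$, we see that it suffices to show that $\mathcal L(g_j)\to1$ implies $\ell(g_j)\to0$. Right translations are reduced to left ones by $x\mapsto x^{-1}$.

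Let $\mathbb K\ne\mathbb C$ and $\nu\ne\sigma$. Then $\nu$ is not left-invariant, so the character $\langle\mathcal L(g)1,1\rangle$ is nontrivial. A set of its extreme components of positive measure therefore satisfies $|\chi(g)|\le e^{-\kappa\|1-g\|^2}$ with a common $\kappa>0$. The claim follows. □

The case $\nu=\sigma$ is treated in Subsection 5.2. From now on $x$ has distribution $\sigma$.

## 2. PROJECTIONS OF A TRANSLATED MATRIX

Fix a finite set $E$ with $n\ge2$ elements. For $h\in G$ put
$$\delta(h)=x_E^{-1}(xh)_E\in G(E).$$
We show that $1-\delta(h)$ is close to a linear function of $1-h$, and that this linear function almost preserves traces of products.

### 2.1. The Differential of the Projection

Work in $G(N)$ with $N$ large, in the notation (0.1). Let $\iota:\mathbb K^E\to\mathbb K^N$ be the inclusion, and let $\Pi=1-\iota\iota^*$. Define
$$S=(1+\Pi x)^{-1},\qquad\Gamma=S-1=-S\Pi x,\qquad W=S\iota=\begin{pmatrix}1\\V\end{pmatrix},\quad V=-(1+P)^{-1}Q.$$
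By the formula for the inverse of a block matrix, the matrix $S$ for $x_N$ is a diagonal block of the matrix $S$ for $x_{N+1}$. So we may regard $\Gamma$ and $W$ as infinite random matrices on $\mathfrak U$.

For a matrix $B$ with finitely many nonzero entries, put
$$\omega(B)=\omega_x(B)=W^*BW.$$
Both $W$ and $\delta(h)$ are invariant under left translations by $G(E)$. Hence they are jointly independent of $x_E$.

**Lemma 2.1.** *We have*
$$xW=\begin{pmatrix}x_E\\-V\end{pmatrix},\qquad WW^*=1+\Gamma+\Gamma^*.\tag{2.1}$$
*If $A^*=-A$, the derivatives along the curve $xe^{tA}$ are*
$$\dot W=\Gamma AW,\qquad\dot x_E=x_E\,\omega(A).\tag{2.2}$$

**Proof.** The first formula follows from the definitions. Next,
$$S+S^*-1=S\bigl[(1+x^*\Pi)+(1+\Pi x)-(1+\Pi x)(1+x^*\Pi)\bigr]S^*=S(1-\Pi)S^*=WW^*.$$
Further, $\dot S=-S\Pi xAS=\Gamma AS$. Since $x_E=\iota^*xW$, this gives $\dot x_E=\iota^*xSAW$.

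Finally, $\iota^*x\Gamma^*=-\iota^*\Pi S^*=0$. Therefore $x_EW^*=\iota^*x(S+\Gamma^*)=\iota^*xS$. □

The last formula in (2.2) is a version of the Wigner–Smith formula of scattering theory.

### 2.2. Moments

Put
$$|B|=\|B\|+|\operatorname{tr}B|,\qquad|B|_E=|B|+|\operatorname{tr}[B]_E|.$$
Note that $|BB'|_E\le3\|B\|\,\|B'\|$.

**Lemma 2.2.** *Let each $\Gamma_i$ be $\Gamma$ or $\Gamma^*$. For $n\ge n_0(p)$,*
$$\bigl\|\operatorname{tr}(B_1\Gamma_1\cdots B_p\Gamma_p)\bigr\|_{L^2(\sigma)}\le C_p\prod_{i=1}^p\frac{|B_i|_E}{\sqrt n}.$$
*The constant does not depend on the sizes of the $B_i$.*

**Proof.** We first show that, for fixed $q$ and large $n$,
$$\mathbb E|\Gamma_{ab}|^q\le C_qn^{-q/2}.\tag{2.3}$$
By symmetry and compatibility in $N$, we may take $N=n+2$. Then $P$ is a $2\times2$ matrix, and
$$|\Gamma_{ab}|\le\|(1+P)^{-1}\|_\infty\,\|\Pi xe_b\|\le2\det(1-P^*P)^{-1}\|\Pi xe_b\|.$$
The vector $xe_b$ is uniform on the sphere, so $\sqrt n\,\|\Pi xe_b\|$ has bounded moments.

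Let $d=\dim\mathbb K$. By [N1, Theorem 1.3], $P$ has density proportional to $\det(1-P^*P)^{\gamma-1}$, where $\gamma=(n-1)d/2$. By [N1, Lemma 1.4], the integral of this function is asymptotic to $\mathrm{const}\cdot\gamma^{-2d}$. Hence every fixed moment of $\det(1-P^*P)^{-1}$ tends to $1$. The Cauchy–Schwarz inequality gives (2.3).

Now take $N\ge n+2p$ so large that all $B_i$ are $N\times N$ matrices. The mean square of the trace is a contraction of the $B_i$ and $B_i^*$ with the mean of a tensor product of $2p$ matrices $\Gamma,\Gamma^*$. This mean tensor is invariant under the unitary groups of $\mathbb K^E$ and of its complement. Over $\mathbb H$ we use the realization by complex matrices of twice the size.

By the first fundamental theorem of invariant theory, the tensor is a linear combination of pairings of its $4p$ indices, where each pair is confined to $E$ or to the complement of $E$. Assign distinct coordinates to distinct pairs. This shows that each coefficient is, up to sign, the mean of a product of $2p$ entries. By (2.3) it is $O(n^{-p})$.

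Contracting a pairing with the matrices gives a product of traces of words in the $B_i,B_i^*$, separated by $\Pi$ or $1-\Pi$. A trace containing at least two of the matrices is bounded by a constant times the product of their Hilbert–Schmidt norms. A trace containing only one is bounded by a constant times $|B_i|_E$. □

### 2.3. The Basic Estimate

For $h\in G$ put
$$\varepsilon(h)=n^{-1/2}\bigl(1+|\operatorname{tr}[1-h]_E|\bigr).$$

**Proposition 2.3.** *If $\ell(h)\le L$ and $n\ge n_0$, then*
$$\mathbb E\,\bigl|1-\delta(h)-\omega(1-h)\bigr|\le C_L\,\varepsilon(h),\qquad\mathbb E\|1-\delta(h)\|^2\le C_L.$$

**Proof.** Write $\varepsilon=\varepsilon(h)$, and note that $\varepsilon\le1+\sqrt2L$. Let $h=e^A$ with $A^*=-A$ and $\|A\|_\infty\le\pi$. Then $\|A\|\le\frac\pi2\|1-h\|$. For $0\le t\le1$ put $B_t=e^{(1-t)A}-1$. The trace norm of $B_t-(1-t)A$ is at most $\|A\|^2/2$. Therefore
$$|A|_E,\ |B_t|_E\le C_L\sqrt n\,\varepsilon.\tag{2.4}$$

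The matrix $1+P$ is singular only if $xv=-v$ for some unit vector $v\perp\mathbb K^E$. This condition has codimension at least $n\ge2$. Hence almost every curve $x^t=xe^{tA}$ avoids it. Consider
$$Z_t=\delta(e^{tA})\bigl(1+\omega_{x^t}(B_t)\bigr),\qquad Z_0=1-\omega_x(1-h),\quad Z_1=\delta(h).$$

By Lemma 2.1,
$$\omega(A)\omega(B)-\omega(AB)=\omega\bigl(A(\Gamma+\Gamma^*)B\bigr),$$
$$\dot W^*BW+W^*B\dot W=\omega(-A\Gamma^*B+B\Gamma A).$$
Since $\dot B_t=-A-AB_t$, we obtain
$$\dot Z_t=\delta(e^{tA})\,\omega_{x^t}(Y_t),\qquad Y_t=A\Gamma B_t+B_t\Gamma A,\tag{2.5}$$
where $\Gamma$ is evaluated at $x^t$.

The point $x^t$ has distribution $\sigma$. Substitute (2.1) into
$$\|\omega(Y_t)\|^2=\operatorname{tr}(WW^*Y_t^*WW^*Y_t),\qquad\operatorname{tr}\omega(Y_t)=\operatorname{tr}(WW^*Y_t).$$
Each term of the first expression contains between two and four factors $\Gamma,\Gamma^*$. Each term of the second contains one or two. By Lemma 2.2 and (2.4), the $L^2$-norm of $|\omega(Y_t)|$ is at most $C_L\varepsilon$.

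In the same way, $\mathbb E\|\omega(A)\|^2\le C_L$. By (2.2), this gives $\mathbb E\|1-\delta(e^{tA})\|^2\le C_L$. Finally,
$$|\dot Z_t|\le\bigl(1+\|1-\delta(e^{tA})\|\bigr)\,|\omega(Y_t)|.$$
Apply the Cauchy–Schwarz inequality and integrate in $t$. □

A *matrix unit* is a matrix whose only nonzero entry is an element of the standard real basis of $\mathbb K$.

**Corollary 2.4.** *Consider a fixed nonempty word in matrices $1-h_a$, their adjoints, and matrix units with indices in $E$. Suppose $\ell(h_a)\le L$. Replacing each $h_a$ by $\delta(h_a)$ changes the trace of the word by a quantity that tends to $0$ in probability, uniformly, as $\varepsilon=\max\varepsilon(h_a)\to0$.*

**Proof.** Let $B_1,\dots,B_p$ be the letters. By (2.1) and Lemma 2.2,
$$\operatorname{tr}\prod_i\omega(B_i)=\operatorname{tr}\prod_i\bigl(B_i(1+\Gamma+\Gamma^*)\bigr)=\operatorname{tr}\prod_iB_i+O_{L^2}(\varepsilon).$$
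The map $\omega$ fixes the matrix units in question. By Proposition 2.3, each $\omega(1-h_a)$ may be replaced by $1-\delta(h_a)$. For $p=1$ we use the estimate of the trace, and for $p\ge2$ the estimates of the Hilbert–Schmidt norms. □

## 3. TRANSLATES AT BOUNDED DISTANCE

### 3.1. Joinings

All marginals of a joining equal $\sigma$. A *test function* on $\mathfrak U^r$ is a linear combination of products $\prod\varphi_a(y_a)$ of bounded measurable functions. It has *level* $k$ if each $\varphi_a$ depends only on $x_k$.

Convergence of joinings means convergence of the integrals of test functions. Since the marginals are fixed, this is equivalent to weak convergence of all projections to $G(n)^r$. Thus the joinings form a compact metrizable convex set. Its extreme points are the ergodic joinings.

For a test function $F$ of level $k\le n$,
$$\int_{G(n)}F(uy)\,du=\sigma_{\mathbf y_n}(F),\qquad\mathbf y_n=\bigl((y_1)_n,\dots,(y_r)_n\bigr).\tag{3.1}$$
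Under any joining, the left side converges almost everywhere to the projection of $F$ onto the $G$-invariant functions, by the reverse martingale theorem.

By Theorem 0.1a) and the invariance of $\sigma$, the map $\mathbf h\mapsto F(x\mathbf h)\in L^2(\sigma)$ is **uniformly continuous** for the metric $\ell$. We often combine this with the inequality
$$\ell(h^{-1}h')^2\le(1+\|1-h\|)\,|h-h'|.\tag{3.2}$$

### 3.2. Types

The *type* of $\mathbf h\in G^r$ is the countable family of traces of all nonempty words in the matrices $1-h_a^{-1}h_b$ and the matrix units. Types converge coordinatewise. Neither the type nor $\sigma_{\mathbf h}$ changes under a simultaneous left translation of $\mathbf h$, so we may assume $h_1=1$.

Sequences will be indexed by $j$, usually suppressed. A sequence in $\overline G$ is *bounded* if $\ell$ is bounded on it. Every bounded sequence of tuples has a subsequence with convergent type. Conversely, a sequence with $h_1=1$ and convergent type is bounded.

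For such a sequence, $1-h_a$ converges entrywise to a Hilbert–Schmidt matrix. The diagonal of that matrix is square summable, so its partial sums are $o(\sqrt n)$. Hence, for $E=\{k+1,\dots,n\}$ with $k\ge0$ fixed,
$$\lim_{n\to\infty}\lim_{j\to\infty}\varepsilon(h_a)=0.\tag{3.3}$$

**Proposition 3.1.** *If the type of $\mathbf h$ converges to $\theta$, then $\sigma_{\mathbf h}$ converges to a joining $\sigma_\theta$ depending only on $\theta$.*

**Proof.** Let $h_1=1$ and $E=\{1,\dots,n\}$. We first show that, for fixed $n$, the tuple $(\omega(1-h_a))_a$ converges in distribution.

The distribution of the $\infty\times n$ matrix $V$ is invariant under left multiplication by finitary unitary matrices. So its first $m$ rows are distributed as $\sqrt m\,O_m\Sigma_m$, where $O_m$ is a uniformly distributed $n$-frame and $\Sigma_m\ge0$ is independent of it. The matrices $\Sigma_m$ are tight, because the first row has a fixed distribution. Letting $m\to\infty$, we see that $V$ is distributed as $\Xi\Sigma$, where $\Xi$ has independent standard Gaussian entries and $\Sigma\ge0$ is independent of $\Xi$.

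In block notation,
$$\omega(D)=D_{11}+D_{12}\Xi\,\Sigma+\Sigma\,\Xi^*D_{21}+\Sigma\,\Xi^*D_{22}\Xi\,\Sigma.$$
Consider the entries of $D_{12}\Xi$, $\Xi^*D_{21}$ and $\Xi^*D_{22}\Xi$ for all $D=1-h_a$. By Wick's formula, their joint moments are fixed polynomials in the coordinates of the type, and so they converge. These entries are Gaussian polynomials of degree at most two with bounded second moments. They therefore have a uniformly bounded exponential moment, and they converge in distribution.

Now let $F$ have level $k\le n$. By (3.1),
$$\sigma_{\mathbf h}(F)=\mathbb E\,\sigma_{\delta(\mathbf h)}(F).$$
Given two late terms $\mathbf h,\mathbf h'$ of the sequence, couple two copies of $x$ so that the matrices $\omega(1-h_a)$ and $\omega(1-h_a')$ are close in probability. Choose first $n$ large and then the two terms sufficiently late. By Proposition 2.3, (3.2) and (3.3), the tuples $\delta(\mathbf h)$ and $\delta(\mathbf h')$ are then close in probability for the metric $\ell$.

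By uniform continuity, $\sigma_{\mathbf h}(F)$ is a Cauchy sequence. Interlacing two sequences shows that the limit depends only on $\theta$. □

**Proposition 3.2.** *Under $\sigma_\theta$, the type of $\mathbf y_n$ converges to $\theta$ in probability. In particular, $\sigma_\theta$ determines $\theta$.*

*The same convergence holds for $((y_a)_E)_a$ with $E=\{k+1,\dots,n\}$, if we use only the matrix units with indices greater than $k$.*

**Proof.** Each coordinate of the type is continuous on $G(E)^r$. Apply Corollary 2.4, let $j\to\infty$, and use (3.3). □

### 3.3. Ergodicity

We need ergodicity for every subgroup $G_k$. The next lemma lets us recover the coordinates that $G_k$ does not move.

**Lemma 3.3.** *Let $E=\{k+1,\dots,n\}$ with $n\ge k+2$. The functions $z\mapsto(zb)_E$, $b\in G(n)$, generate the $\sigma$-algebra of $G(n)$ modulo null sets.*

**Proof.** Let $b$ run over a countable dense set. It suffices to show that these functions separate the points at which they are all defined.

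Suppose that they agree at $z$ and $cz$. Then $(cg)_E=g_E$ on an open dense set of $g$. By (2.2), $\omega_{cg}(A)=\omega_g(A)$ there, for every skew-Hermitian $A$. For
$$A=\begin{pmatrix}0&-B^*\\B&0\end{pmatrix}$$
we have $\omega(A)=V^*B-B^*V$. Thus $(V(cg)-V(g))^*B$ is Hermitian for all $B$. Since $E$ has at least two elements, $V(cg)=V(g)$.

By (2.1), $c$ fixes the columns of $\binom{g_E}{-V(g)}$. By continuity this holds for all $g$ near $1$. These columns span $\mathbb K^n$, so $c=1$. □

**Proposition 3.4.** *The joining $\sigma_\theta$ is ergodic for left translations by $G_k$, for every $k\ge0$.*

**Proof.** Put $E_n=\{k+1,\dots,n\}$. Let $F$ be a product of bounded functions of finitely many matrices $(y_ab_i)_{E_m}$, with $b_i\in G$. By Lemma 3.3, such products span a dense subspace of $L^2(\sigma_\theta)$.

The enlarged tuple $(h_ab_i)_{a,i}$ also has convergent type, and its limit joining is the distribution of $(y_ab_i)$. By Proposition 3.2, the type of $\mathbf z_n=((y_ab_i)_{E_n})$ converges in probability to a constant. Here we identify $G_k$ with $G$ by renumbering the coordinates.

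By (3.1), the average of $F$ over $G(E_n)$ is the integral of a fixed test function against $\sigma_{\mathbf z_n}$. By Proposition 3.1, it converges in probability to a constant. So the projection of $F$ onto the $G_k$-invariant functions is constant. □

### 3.4. Proof of Theorem 0.3a)

By Propositions 3.1 and 3.2, it suffices to identify limit types with classes of colligations. Put $D_a=1-h_a$.

*Every bounded sequence with $h_1=1$ has a subsequence tending to a colligation.* Let $u_1,u_2,\dots$ be eigenvectors of $\sum D_a^*D_a=\sum D_aD_a^*$, in decreasing order of the eigenvalues. Orthonormalize $e_1,u_1,e_2,u_2,\dots$, omitting dependent vectors. Let $I$ map the resulting basis to a fixed orthonormal basis.

On the complement of the first $2m$ basis vectors, $ID_aI^*$ and its adjoint have operator norm $O(m^{-1/2})$. So, along a subsequence, $ID_aI^*$ converges in operator norm to $1-g_a$, with $g_a$ in the Hilbert–Schmidt group. Each $Ie_i$ stays in a fixed finite-dimensional space, so we may assume that it converges. Identify the closed span of these limits with $H$, and embed its complement in $H'$.

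The remainders $N_a=ID_aI^*-(1-g_a)$ tend weakly to zero in the Hilbert–Schmidt space. Hence
$$\|h_a-h_b\|^2=\|g_a-g_b\|^2+\|N_a-N_b\|^2+o(1).$$
A limit of the real Gram matrices of the $N_a$ gives the vectors $v_a$. Limits of $\operatorname{Im}\tau(h_a)$ give the numbers $t_a$.

*Every colligation occurs.* Let $I$ fix $e_1,\dots,e_j$ and map the remaining basis vectors onto the basis of $H'$. Take for $h_a$ the direct sum of three blocks:

1. An element of $G(2j)$ whose image under $I$ approximates $g_a$ in the Hilbert–Schmidt norm.
2. The matrix $\exp\sum_i v_{ai}A_i$, where $A_1,\dots,A_r$ are orthonormal real skew-symmetric matrices with $\|A_i\|_\infty\to0$.
3. Over $\mathbb C$, a scalar block $e^{is_a/M}1_M$, with $s_a$ chosen to adjust $\operatorname{Im}\tau(h_a)$ and $M$ very large.

*If $\mathbf h$ tends to $\mathfrak c$, its type converges to a limit depending only on the class of $\mathfrak c$.* After applying $I$, the letters converge in operator norm and are bounded in the Hilbert–Schmidt norm. So traces of words of length at least three converge to the corresponding traces for $(g_a)$. The same is true for words containing a matrix unit.

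The identity $D_a^*=-D_a+D_a^*D_a$ expresses the remaining traces through these and the numbers $\tau(h_a)$ and $\operatorname{Re}\operatorname{tr}D_a^*D_b$. Their limits are prescribed by $\mathfrak c$.

*The limit type determines the class of $\mathfrak c$.* Two colligations of the same type give two $*$-representations $\pi,\pi'$ of the algebra of words by Hilbert–Schmidt operators, with
$$\operatorname{tr}\pi(abc)=\operatorname{tr}\pi'(abc).$$
Complexify if $\mathbb K\ne\mathbb C$. The norm closure of the image of $\pi\oplus\pi'$ is a $C^*$-algebra of compact operators, and the equality extends to all $b$ in this closure.

Take $b$ to be a minimal projection and $c=a^*$. We find that each nonzero irreducible representation has the same multiplicity in $\pi$ and $\pi'$. So their nondegenerate parts are unitarily equivalent. The equivalence commutes with the matrix units. It is therefore a central scalar on $H$, which we can divide out. The numbers $|v_a-v_b|$ and $t_a$ are now read off from $\tau(h_a^{-1}h_b)$. □

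## 4. MIXING

### 4.1. The Statement

Call a sequence of functions on $\mathfrak U$ *local* if it has the form
$$f(x)=F(x\beta_1,\dots,x\beta_m)=F(x\boldsymbol\beta),$$
where $F$ is a fixed test function of finite level and the $\beta_a\in G$ are bounded sequences. Local sequences form an algebra. It is closed under complex conjugation and under right translations by bounded sequences.

**Proposition 4.1.** *Let $f_1,\dots,f_q$ be local sequences. Let $g_i\in\overline G$ be sequences with $\ell(g_i^{-1}g_{i'})\to\infty$ for $i\ne i'$. Then*
$$\int\prod_if_i(xg_i)\,d\sigma-\prod_i\int f_i\,d\sigma\to0.$$

This implies Theorem 0.2, by approximation of the $\varphi_a$ with functions of $x_k$. In the proofs we freely pass to subsequences.

### 4.2. Central Translations for $\mathbb K=\mathbb C$

Write the eigenvalues of a Haar distributed matrix in $\mathrm U(N)$ as $-e^{iy/N}$, with $y\in\mathbb R/2\pi N\mathbb Z$. Let $u_y$ be the unit eigenvectors. For a nonrandom matrix $B$ and a real function $c$ with $\int c\,dy=0$,
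$$\mathbb E\Bigl|N\sum_yc(y)\,u_y^*Bu_y\Bigr|^2\le|B|^2\int c^2\,dy.\tag{4.1}$$

Indeed, given the eigenvalues, the expression has mean $\operatorname{tr}B\cdot\sum c(y)$ and variance at most $2\|B\|^2\sum c(y)^2$. The sum $\sum c(y)$ has mean zero. Since the eigenvalues form a determinantal process with a Hermitian kernel, its variance is at most $\mathbb E\sum c(y)^2=\frac1{2\pi}\int c^2$.

**Lemma 4.2.** *Proposition 4.1 holds when $g_i=z_{t_i}$.*

**Proof.** *Step 1: a model for the flow.* Let $X(x)$ be the infinite matrix with $[X]_N=(1+x_N)^{-1}$, and put $X^t=X(xz_t)$. By Theorem 0.1a), $X^t$ is the entrywise limit in probability of
$$(1+e^{-it/N}x_N)^{-1}=\frac12+\frac i2\sum_y\cot\frac{y-t}{2N}\;u_yu_y^*.$$

The points $y$ converge in distribution to the sine process. The vectors $\sqrt N u_y$, with random phases, converge to independent standard Gaussian sequences $\xi_y$, independent of the points. By (4.1), the terms with $|y-t|>\rho$ contribute $O(1/\rho)$ to the mean square of each entry. Therefore, jointly in distribution for any finite set of $t$,
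$$X^t=\lim_{\rho\to\infty}X^t_\rho,\qquad X^t_\rho=\frac12+i\sum_{|y-t|\le\rho}\frac{\xi_y\xi_y^*}{y-t}.\tag{4.2}$$
Compare [BO1] and [Q] for $t=0$, and [AW] for the scalar case. Thus $z_t$ shifts the sine process.

*Step 2: truncation.* Fix $E=\{1,\dots,n\}$. Let $D$ be a nonrandom finite matrix with $|D|$ bounded. Condition on the points and on the first $n$ coordinates of all $\xi_y$. The rows with indices greater than $n$ of the pair $X^t_\rho\iota$, $(X^t-X^t_\rho)\iota$ are then independent, identically distributed, centered Gaussian vectors.

For either matrix $Y$ of this pair, let $s(Y)$ be the squared norm of its top block plus the conditional mean square of one later row. For $Y,Y'$ in the pair, the conditional mean square of $Y^*DY'$ is at most $C_n|D|^2s(Y)s(Y')$. The quantity $s$ is bounded in probability for the first matrix, and has mean $O(1/\rho)$ for the second.

It follows that $[X^t]_n$ and $[X^{t*}DX^t]_n$ are tight. As $\rho\to\infty$, they are approximated in probability by the same expressions in $X_\rho^t$, uniformly in $t$ and $D$.

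*Step 3: independence.* We have $|t_i-t_{i'}|\to\infty$. The restrictions of the sine process to the intervals $[t_i-\rho,t_i+\rho]$ are asymptotically independent in total variation. Indeed, the kernel on their union becomes block diagonal, so the Janossy densities converge and Scheffé's lemma applies. The marks $\xi_y$ are independent.

By (2.1), $(1+x)W=\iota(1+x_n)$. Hence
$$1+x_n=[X]_n^{-1},\qquad\omega(D)=(1+x_n)^*[X^*DX]_n(1+x_n).$$
Write $f_i(x)=F_i(x\boldsymbol\beta_i)$ and $x^i=xz_{t_i}$. Put
$$u_i=(x^i)_n,\qquad M_i=\bigl(\omega_{x^i}(1-\beta_{ia})\bigr)_a.$$
We conclude that the pairs $(u_i,M_i)$ are independent in every joint limit distribution.

*Step 4: conclusion.* Assume that the types of $(1,\boldsymbol\beta_i)$ converge and that $n$ exceeds the levels of the $F_i$. Let $\boldsymbol\delta_i$ be the tuple $\delta(\boldsymbol\beta_i)$ evaluated at $x^i$, so that $f_i(x^i)=F_i(u_i\boldsymbol\delta_i)$.

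Pass to a joint limit distribution of the triples $(u_i,M_i,\boldsymbol\delta_i)$. The integral in question converges, because each $u_i\delta_{ia}$ is Haar distributed. In the limit, $u_i$ is Haar distributed and independent of $(M_i,\boldsymbol\delta_i)$.

Let $\hat\delta_{ia}$ be a point of $G(n)$ nearest to $1-M_{ia}$ in the norm $|\cdot|$, chosen measurably. By Proposition 2.3, (3.2), (3.3) and uniform continuity,
$$\mathbb E\,\bigl|F_i(u_i\boldsymbol\delta_i)-F_i(u_i\hat{\boldsymbol\delta}_i)\bigr|\to0\qquad(n\to\infty).$$
The variables $F_i(u_i\hat{\boldsymbol\delta}_i)$ are independent, and the lemma follows. □

### 4.3. Translations Close to the Identity in Operator Norm

Here $\mathbb K$ is arbitrary again.

**Lemma 4.3.** *Let $f(x)=F(x\boldsymbol\beta)$ be local, with $F$ of level $k$ and $\int f\,d\sigma\to0$. Suppose that the $j$-th tuple $\boldsymbol\beta$ fixes $e_{k+1},\dots,e_j$, and that the type of $(1,\boldsymbol\beta)$ converges.*

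*There is a function $\zeta(s)$, tending to $0$ as $s\to\infty$, with the following property. If a sequence $b\in G$ satisfies*
$$\|1-b\|_\infty\to0,\qquad\tau(b)\to s>0,\qquad\operatorname{tr}(1-b)(1-\beta_a^{\pm1})\to0,\tag{4.3}$$
*then*
$$\limsup\Bigl|\int f(xb)\overline{f(x)}\,d\sigma\Bigr|\le\zeta(s).$$

**Proof.** Let $\eta=\lim\sigma_{\boldsymbol\beta}$. An element $u\in G_k\cap G(j)$ commutes with the $\beta_a$, so (1.3) gives $f(ux)=f(xu)$. Hence
$$\psi(u)=\int F(uy)\overline{F(y)}\,d\eta=\lim\int f(xu)\overline{f(x)}\,d\sigma$$
is a central positive definite function on $G_k$. Write $\psi=\int\chi\,d\mu(\chi)$ as in Subsection 1.1.

The mass of the trivial character is at most the squared norm of the projection of $F$ onto the $G_k$-invariant functions. By Proposition 3.4, this is zero.

Over $\mathbb C$, the formula for $\psi$ extends to $u=z_t$ by uniform continuity. By (1.1), $\psi(z_t)=\int e^{-itc(\chi)}d\mu$. Lemma 4.2, with a diagonal choice of $j$, shows that $\psi(z_t)\to0$ as $|t|\to\infty$. Thus the distribution of $c(\chi)$ has no atoms. In particular, the characters $\det^p$ have mass zero.

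By (1.2) and dominated convergence,
$$\zeta(s):=\sup\{|\psi(u)|:\ \|1-u\|^2\ge s\}\to0\qquad(s\to\infty).$$

Let $u_M\in G_k$ be the direct sum of $M$ plane rotations through the angle $\sqrt{s/M}$. Let $M\to\infty$ so slowly that $u_M\in G(j)$ and
$$\int f(xu_M)\overline{f(x)}\,d\sigma-\psi(u_M)\to0.$$
This sequence satisfies (4.3) and the required bound.

It remains to observe that (4.3) determines the limit type of $(1,\boldsymbol\beta,b\boldsymbol\beta)$. A word containing $1-b^{\pm1}$ has limit trace zero if its length is at least three, or if it contains a letter of another kind. The remaining limits are
$$\operatorname{tr}(1-b^{\pm1})\to s,\qquad\operatorname{tr}(1-b)(1-b^{-1})\to2s,\qquad\operatorname{tr}(1-b^{\pm1})^2\to-2s.$$
By Proposition 3.1, the integral has the same limit for $b$ as for $u_M$. □

### 4.4. Proof of Proposition 4.1

We use induction on $q$, the case $q=1$ being trivial. As in [Mo] and [BEG], we find an additional approximate invariance of the integral and average over it.

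By uniform continuity and a change of variable, we may assume that $g_i\in G$ and $g_1=1$. Put $\varrho=\max\|1-g_i\|$.

Suppose that $\varrho$ is bounded. Then $\mathbb K=\mathbb C$, and $g_i=z_{t_i}\gamma_i$ with $t_i=\operatorname{Im}\tau(g_i)$ and $\gamma_i$ bounded. Approximate $\gamma_i$ by elements of $G$, absorb them into $f_i$, and apply Lemma 4.2.

Suppose now that $\varrho=\|1-g_q\|\to\infty$. By the induction hypothesis, we may subtract a constant from $f_q$ and assume $\int f_q\to0$. We must show that
$$\mathcal I=\int\prod_if_i(xg_i)\,d\sigma\to0.$$

Write $f_i(x)=F_i(x\boldsymbol\beta_i)$, with all $F_i$ of level $k$. By (1.3), a simultaneous conjugation of all $g_i$ and $\beta_{ia}$ by an element of $G_k$ does not change our integrals. So we may assume that these matrices fix $e_{k+1},\dots,e_j$ and lie in some $G(N)$, $N>j$. We may also assume that the type of $(1,\boldsymbol\beta_q)$ converges. Let $\zeta$ be the function of Lemma 4.3 for $f_q$.

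Fix $M\in\mathbb N$ and $\rho>0$, and put $\alpha=\rho/\varrho$. Let $Y$ be the span of $e_{j+1},\dots,e_N$. Choose coordinate copies $Y_1,\dots,Y_M$ of $Y$, orthogonal to each other and to $\mathbb K^N$. Let $J_m$ equal $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ on $Y\oplus Y_m$ and zero elsewhere. For $h\in G(N)$ put
$$h^{(m)}=e^{\alpha J_m}he^{-\alpha J_m}.$$

With $D=1-h$, we have in the Hilbert–Schmidt norm
$$h-h^{(m)}=\alpha[J_m,D]+O(\alpha^2\|D\|).\tag{4.4}$$
The commutator has nonzero blocks only between $\mathbb K^N$ and $Y_m$. Therefore
$$\tau(h^{-1}h^{(m)})=\operatorname{tr}(h^{-1}-1)(h-h^{(m)})=O(\alpha^2\|D\|^2).$$
Thus $\ell(\beta_{ia}^{-1}\beta_{ia}^{(m)})\to0$, while the sequences $g_i^{-1}g_i^{(m)}$ are bounded.

Conjugation by $e^{\alpha J_m}\in G_k$ and uniform continuity now give
$$\mathcal I=\int f_1(x)\prod_{i\ge2}f_i\bigl(xg_i^{(m)}\bigr)\,d\sigma+o(1).$$
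Average over $m$ and apply the Cauchy–Schwarz inequality:
$$|\mathcal I|^2\le\frac C{M^2}\sum_{m,m'}\int\prod_{i\ge2}f_i\bigl(xg_i^{(m)}\bigr)\overline{f_i\bigl(xg_i^{(m')}\bigr)}\,d\sigma+o(1).\tag{4.5}$$
The $i$-th factor is the value at $xg_i$ of a local sequence. By the induction hypothesis, each integral equals the product of the integrals of its factors, up to $o(1)$.

For $m\ne m'$, the factor with $i=q$ has integral
$$\int f_q(xb)\overline{f_q(x)}\,d\sigma,\qquad b=\bigl(g_q^{(m')}\bigr)^{-1}g_q^{(m)}.$$
We check (4.3). Clearly $\|1-b\|_\infty=O(\alpha)$. By (4.4),
$$1-b=\alpha\,g_q^{-1}[J_m-J_{m'},\,1-g_q]+o(1)$$
in the Hilbert–Schmidt norm. The main term is orthogonal to every matrix supported on $\mathbb K^N$. Its squared norm is $\alpha^2(4\varrho^2+O(k))$, which tends to $4\rho^2$. Finally, interchanging $Y_m$ and $Y_{m'}$ conjugates $b$ to $b^{-1}$, so $\tau(b)$ is real. Thus (4.3) holds with $s=2\rho^2$.

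Lemma 4.3 and (4.5) give
$$\limsup|\mathcal I|^2\le C'\bigl(M^{-1}+\zeta(2\rho^2)\bigr),$$
where $C'$ depends only on the sup-norms of the $F_i$. Let $M,\rho\to\infty$. □

## 5. RIGIDITY

### 5.1. Proof of Theorem 0.3b)

Let $\eta$ be an ergodic joining. By (3.1), $\sigma_{\mathbf y_n}\to\eta$ for almost every $y$. Thus **every ergodic joining is a limit of joinings $\sigma_{\mathbf h}$ with $\mathbf h\in G^r$.**

Pass to a subsequence along which each $\ell(h_a^{-1}h_b)$ is bounded or tends to infinity. Boundedness is an equivalence relation on the indices. We may assume that the type of each block converges. By Proposition 4.1, $\eta$ is the product of the limits for the blocks. By Subsection 3.4, these limits are joinings $\sigma_{\mathfrak c}$.

Conversely, let $\sigma_{\mathfrak c}=\lim\sigma_{\mathbf h}$. Choose $u_m\in G_m$ with $\ell(u_m)\to\infty$. Let $F,F'$ be test functions of level $k\le m$. By (1.3),
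$$\int F(u_my)F'(y)\,d\sigma_{\mathfrak c}=\lim_j\int F\bigl(xu_m\cdot u_m^{-1}\mathbf hu_m\bigr)F'(x\mathbf h)\,d\sigma.$$
The tuples $u_m^{-1}\mathbf hu_m$ are bounded. Proposition 4.1, with a diagonal choice of $j$, shows that this expression tends to $\sigma_{\mathfrak c}(F)\sigma_{\mathfrak c}(F')$ as $m\to\infty$.

So translations by $u_m$ converge weakly in $L^2(\sigma_{\mathfrak c})$ to the projection onto the constants. The same holds for any product of such joinings, which is therefore ergodic.

Finally, $a$ and $b$ lie in the same block exactly when $\tau\bigl((y_a)_n^{-1}(y_b)_n\bigr)$ is bounded in probability. Within a block this follows from Proposition 3.2. For different blocks, this quantity is $n$ minus the trace of a Haar distributed matrix. Hence the partition is unique. □

### 5.2. Proofs of Theorem 0.1b) for $\nu=\sigma$ and of Theorem 0.4a)

Suppose $\mathcal R(g_j)\to1$. Then $\sigma_{(1,g_j)}\to\sigma_{(1,1)}$. By Theorem 0.2, the sequence $g_j$ is bounded. By Proposition 3.2, every limit of the types of $(1,g_j)$ equals the type of $(1,1)$. Hence $\tau(g_j)\to0$. This completes the proof of Theorem 0.1.

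Let $\Theta:\mathfrak U\to\mathfrak U$ commute with left translations. The distribution of $(x,\Theta x)$ is an ergodic joining, so it is a limit of joinings $\sigma_{(1,h_j)}$. This means that $\mathcal R(h_j)\varphi\to\varphi\circ\Theta$ weakly for every $\varphi\in L^2(\sigma)$. The norms agree, so the convergence is strong. By the preceding paragraph, $h_j$ is a Cauchy sequence. Its limit $h\in\overline G$ is the unique element with $\Theta x=xh$ almost everywhere. □

### 5.3. Proof of Theorem 0.4b)

**Lemma 5.1.** *Let $f\in L^2(\sigma)$ be nonconstant. If $\|\mathcal R(h_j)f-f\|\to0$, then $h_j$ has a subsequence converging in $\overline G$.*

**Proof.** We may assume $h_j\in G$. By Theorem 0.2, there is a number $L$ such that $\ell(h)\le L$ whenever $\|\mathcal R(h)f-f\|$ is sufficiently small. In particular, for every fixed $m$,
$$\ell(h_{j_1}\cdots h_{j_m})\le L\tag{5.1}$$
when all the indices are large.

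Pass to a subsequence along which $h_j$ converges weakly to a contraction $h$ and $\tau(h_j)\to\tau_0$. Write $\operatorname{Re}B=(B+B^*)/2$. The matrices $\operatorname{Re}(1-h_j)$ are nonnegative, so Fatou's lemma gives
$$\kappa:=\operatorname{Re}\tau_0-\operatorname{tr}\operatorname{Re}(1-h)\ge0.$$
Also, $1-h_j\to1-h$ weakly in the Hilbert–Schmidt space. By (0.2) and induction on $m$,
$$\lim_{j_1}\cdots\lim_{j_m}\operatorname{Re}\tau(h_{j_1}\cdots h_{j_m})=\operatorname{tr}\operatorname{Re}(1-h^m)+m\kappa\ge m\kappa.$$
Now (5.1) forces $\kappa=0$.

The $i$-th row and the $i$-th column of $1-h_j$ both have squared norm $2\operatorname{Re}(1-h_j)_{ii}$. Since $\kappa=0$, the tails of the sums of these numbers are uniformly small. Hence $\|h_j-h\|\to0$. As $\tau(h_j)$ also converges, the sequence converges in $\overline G$. □

We finish by Veech's argument. Let $\mathcal F$ be a nontrivial invariant sub-$\sigma$-algebra. Let $K$ be the group of $h\in\overline G$ such that $\mathcal R(h)$ fixes every function in $L^2(\mathcal F)$. By the lemma, $K$ is compact.

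Define a joining $\eta$ by
$$\int\varphi(y_1)\varphi'(y_2)\,d\eta=\int\varphi\;\mathbb E(\varphi'\mid\mathcal F)\,d\sigma.$$
Almost every ergodic component of $\eta$ satisfies $f(y_1)=f(y_2)$ for all $f$ in a countable set of bounded functions dense in $L^2(\mathcal F)$. Write such a component as $\lim\sigma_{(1,h_j)}$. Then $\|\mathcal R(h_j)f-f\|\to0$ for all these $f$. By the lemma, the component equals $\sigma_{(1,h)}$ for some $h\in K$.

Consequently, every bounded $K$-invariant function $\varphi$ satisfies $\varphi(y_1)=\varphi(y_2)$ almost everywhere for $\eta$. Thus $\|\mathbb E(\varphi\mid\mathcal F)\|=\|\varphi\|$, and $\varphi$ is $\mathcal F$-measurable. □

**Remark.** The inverse limits of Stiefel manifolds in [N1, §3.6], with their invariant measures, are the examples $K=\mathrm{SO}(p)$, up to the inversion $x\mapsto x^{-1}$. □

### 5.4. Proof of Theorem 0.5

We use the following result of [BO1] and [BNN]: for $\sigma$-almost every $x$, the configurations $\{y:-e^{iy/N}\in\operatorname{spec}x_N\}$ converge vaguely to a configuration $\mathcal P(x)$, which is distributed as the sine process. In the convention of [BNN], the matrices are $-x_N$.

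Take $U=x_N$. Then $UA_a=(xA_a)_N$, and $xA_a$ has distribution $\sigma$. Hence the distance between $\mathcal P_a$ and $\mathcal P(xA_a)$ tends to zero in probability, uniformly in $A_a$. The limit laws of $(\mathcal P_a)$ are therefore the images under $\mathcal P^{\times r}$ of the limit points of $\sigma_{(A_1,\dots,A_r)}$. Theorems 0.2 and 0.3, together with Subsection 5.1, give every assertion except the necessity of the condition for independence.

Suppose that $h=A_a^{-1}A_b$ is bounded along a subsequence. As in Subsection 2.3, write $h=e^A$ with $|A|$ bounded. Take a nonzero smooth real function $\varphi$ with compact support, and put
$$\Lambda_\rho(\mathcal P)=\sum_{y\in\mathcal P}\varphi(y/\rho).$$
Along the curve $UA_ae^{tA}$, every matrix is Haar distributed, and the points move with velocities $-iNu_y^*Au_y$. Apply (4.1) with $c(y)=\varphi'(y/\rho)/\rho$ and integrate in $t$. For large $N$ we obtain
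$$\mathbb E\,|\Lambda_\rho(\mathcal P_a)-\Lambda_\rho(\mathcal P_b)|^2\le C/\rho.$$

By Fatou's lemma, this bound holds in any limit. For independent sine processes, the left side is twice the variance of $\Lambda_\rho$. As $\rho\to\infty$, this variance tends to a positive multiple of $\int|s|\,|\hat\varphi(s)|^2ds$. So the limit processes are not independent. □
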